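# Maximality of $S_n$ in $S_n^+$ and uniqueness of half-liberation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Banica–Bichon maximality conjecture: for every $n$, no compact quantum group lies strictly between $S_n$ and $S_n^+$. By the same method we show that the only compact quantum groups between $O_n$ and $O_n^+$ are $O_n$, $O_n^*$ and $O_n^+$.

## 1. Introduction

The Hopf $*$-algebra of the free orthogonal quantum group $O_n^+$ is universally generated by the self-adjoint entries of an orthogonal $n\times n$ matrix $u$. Requiring the entries to be projections gives Wang's quantum permutation group $S_n^+$ [W]. Requiring $abc=cba$ for all entries gives the half-liberated group $O_n^*$ [BS].

**Theorem A.** For every $n$, a compact quantum group $G$ with $S_n\subseteq G\subseteq S_n^+$ equals $S_n$ or $S_n^+$.

**Theorem B.** For every $n$, a compact quantum group $G$ with $O_n\subseteq G\subseteq O_n^+$ equals $O_n$, $O_n^*$ or $O_n^+$.

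**Previous results.** Theorem A was conjectured by Banica and Bichon. It was known only for $n\le5$: see [W] for $n\le 3$, [BB] for $n=4$, and [B] for $n=5$. For general $n$, it was known that a counterexample cannot be easy [BCS], and cannot be defined by linear combinations of two [B] or three [M] partitions. Its moments must also agree with those of $S_n^+$ up to order five (Freslon–Speicher, see [M]) and order six (McCarthy [M], 2026).

Theorem B answers a problem stated by Banica, Bichon, Collins and Curran [BBCC], who proved that nothing lies strictly between $O_n$ and $O_n^*$. It was known for $n\le2$ (see [BBCC]), for easy $G$ [BV], and at easiness level two [B].

**What is new** is Theorem A for all $n\ge6$ and Theorem B for all $n\ge3$. We quote the smaller cases and the theorem of [BBCC].

**Method.** We study words in the $u_{ij}$, evaluated at a classical point of an unknown $G$, by separating them according to length, and by Haar averaging, which projects onto intertwiners. Banica and Goswami [BG] study the spheres of $O_n,O_n^*,O_n^+$ by similar operations on words in the coordinates.

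Suppose that $G$ first differs from the free quantum group at level $k$. The normalized character values of the point must then fluctuate at level $k+1$. But averaging over a large irreducible representation forces this fluctuation to be small. For a transposition or a small rotation, the two estimates conflict unless $k$ is small. The case of $S_6$ needs an additional argument.

The positivity we use is that of multipliers on tensor categories [PV, NY]. The gain from a large irreducible representation is the multiplicity trick of Sarnak–Xue [SX]. Section 4 is a variant of Jones's quadratic tangles computation [J].

## 2. Set-up

Let $V=\mathbb C^n$ be the fundamental representation, $\chi$ its character, and $h$ the Haar state. We treat two cases together.

- **Case (S):** $S_n\subseteq G\subsetneq S_n^+$, with $n\ge6$ and $\delta=\sqrt n$.
- **Case (O):** $O_n\subseteq G\subsetneq O_n^+$, with $n\ge3$ and $\delta=n$.

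We use the standard shaded diagram calculus (see [J]), in which every object has a left and a right *type*, $+$ or $-$.

In case (S), the objects are finite-dimensional $G$-equivariant Hilbert bimodules over $\mathbb C$ (type $+$) and $\mathbb C^n$ (type $-$). Thus objects of type $(+,+)$ are representations of $G$. Let $X$ be $\mathbb C^n$ as a $\mathbb C$–$\mathbb C^n$ bimodule, so that $X\bar X=V$. In case (O), all objects are representations, the types are formal labels, and $X=\bar X=V$.

In both cases $X$ has dimension $d(X)=\delta$. Write $\operatorname{Tr}$ for the spherical trace, $\|T\|_2^2=\operatorname{Tr}T^*T$, and $\Pi_\alpha$ for the projection onto a subobject $\alpha$. Rotations of morphisms are unitary for $\|\cdot\|_2$.

Let $W_m$ be the alternating word in $X,\bar X$ of length $m$. We indicate its left type by a superscript when needed. The caps $\cap_i$ and cups $\cup_i=\cap_i^*$ on strands $i,i+1$ generate the Temperley–Lieb (TL) morphisms, which are exactly the intertwiners of $S_n^+$, respectively $O_n^+$. In case (S), $\operatorname{End}(W_m)\cong\operatorname{Fix}(V^{\otimes m})$, and TL diagrams correspond to noncrossing partitions.

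Define polynomials by $c_0=1$, $c_1=x$, $c_{m+1}=xc_m-c_{m-1}$. Write $\delta=q+q^{-1}$ with $q>1$, and put
$$d_m=c_m(\delta)=\frac{q^{m+1}-q^{-m-1}}{q-q^{-1}},\qquad\text{so that}\qquad d_{m+1}>qd_m .$$
Let $P_m$ denote both the Jones–Wenzl projection on $W_m$ and its range, which has dimension $d_m$. Wenzl's recursion is
$$P_{m+1}=P_m\otimes1-\tfrac{d_{m-1}}{d_m}(P_m\otimes1)\cup_m\cap_m(P_m\otimes1).\tag{1}$$
By induction it gives
$$\cap_m(P_m\otimes1)=P_{m-1}\sum_{i=1}^m(-1)^{m-i}\tfrac{d_{i-1}}{d_{m-1}}\cap_i .\tag{2}$$

In TL, the projection $P_a\otimes P_a$ on $W_a\bar W_a=W_{2a}$ decomposes as $P_{2a}\oplus P_{2a-2}\oplus\dots\oplus P_0$. For $a\ge2$ put $T_a=P_{2a-2}\cap_a(P_a\otimes P_a)$. Formula (2) and its mirror image give $T_aT_a^*=(\delta-2d_{a-2}/d_{a-1})P_{2a-2}$. So the projection onto the summand $P_{2a-2}$ is
$$\kappa_aT_a^*T_a,\qquad \kappa_a=\frac{d_{a-1}}{q^a+q^{-a}}<\frac1{q-q^{-1}}.\tag{3}$$

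By Tannaka–Krein duality there is a least $k\ge2$ such that $\operatorname{End}(W_k)$ is larger than its TL subspace. We call $k$ the **level** of $G$, and let $r\ge1$ be the codimension.

Write $T^\circ$ for the component of a morphism orthogonal to TL. The map $T\mapsto T^\circ$ commutes with rotations and with composition by TL morphisms. It kills every morphism with $2m<2k$ boundary points. Hence a morphism with $2k$ boundary points that is orthogonal to TL is killed by every cap.

Consequently $P_m$ is simple for $m<k$, and $\dim\operatorname{End}(P_k)=1+r$. Adding a strand to $P_m$ gives $P_{m-1}\oplus P_{m+1}$, so Frobenius reciprocity yields
$$P_{k-1}\text{ occurs in }P_{k+1}\text{ with multiplicity }r.\tag{4}$$
We will also use the following consequence of simplicity. If $m<k$ and $\alpha$ is a subobject of $P_m$ with one strand added, then
$$\text{the partial trace of }\Pi_\alpha\text{ over that strand is }\tfrac{d(\alpha)}{d_m}P_m.\tag{5}$$

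## 3. The main inequality

Call $t\in[2,\delta)$ **admissible** in the following situations.

- In case (S), there is a state $\omega$ on $\mathcal O(G)$ with $\omega(\chi\,\cdot)=\omega(\cdot\,\chi)=t^2\omega$.
- In case (O), $t$ is the trace of some $g\in O_n$. We then put $\omega=\mathrm{ev}_g$.

Fix an admissible $t$ and write $c_m=c_m(t)$.

For a representation $Y$ put $\tau(Y)=\omega(\chi_Y)$. In case (S), extend $\tau$ as follows. Complete an object $Y$ to a representation $\tilde Y$ by adding one strand at each end of type $-$. If $j$ strands were added, put $\tau(Y)=t^{-j}\tau(\tilde Y)$.

In both cases $\tau$ is additive, equals $1$ on the unit objects, and is multiplied by $t$ when a strand is added on either side. In particular $\tau(P_m)=c_m$.

Let $\phi_Y\in\operatorname{End}(Y)$ act as the scalar $\tau(\alpha)/d(\alpha)$ on each simple summand $\alpha$. This family is natural in $Y$. The partial trace of $\phi$ over an end strand is again natural, and comparing traces shows that it equals $t\phi$.

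For objects $A,B$ of the same left type, rotate $\phi_{\bar AB}$ to obtain
$$K(A,B)\in\operatorname{Hom}(B\bar B,A\bar A).$$

**Lemma 1.** The matrix $\begin{pmatrix}K(A,A)&K(A,B)\\K(B,A)&K(B,B)\end{pmatrix}$ is positive.

*Proof.* For a representation $Y$, the orthogonal projection of $(\mathrm{id}\otimes\omega)(u^Y)$ onto the intertwiners is $\phi_Y$, as one sees on each isotypic component. Take $Y=\bar AA$, where $A$ is a representation with coefficients $a_{ij}$. Rotation permutes tensor indices and turns $(\mathrm{id}\otimes\omega)(u^Y)$ into the Gram matrix $\omega(a_{ij}^*a_{lm})$, with rows $(j,i)$ and columns $(m,l)$.

Thus $K(A,A)$ is the image of a positive matrix under the trace-preserving conditional expectation onto the intertwiners. Applying this to $A\oplus B$ proves the lemma for representations.

In case (S), if $A$ has type $(+,-)$, then $tK(A,B)$ is $K(A\bar X,B)$ followed by the middle cap. The same holds for $B$. So the matrix is a compression of a positive one. Finally, if $A,B$ have left type $-$, then $\delta K(A,B)$ is the partial trace of $K(XA,XB)$ over both outer strands, and partial traces preserve positivity. ∎

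Put $K_{ab}=K(W_a,W_b)$, for either left type. Naturality and the partial trace property of $\phi$ give three rules.

- **(K1)** Morphisms slide from $W_a$ to $\bar W_a$. Hence $(P_a\otimes P_a)K_{ab}=(P_a\otimes1)K_{ab}$. For $i\ne a$, the morphism $\cap_iK_{ab}$ factors through a cup, so it is killed by $P_{2a-2}$.
- **(K2)** $\cap_aK_{ab}=tK_{a-1,b}$.
- **(K3)** The right partial trace of $K_{aa}$ is $1\otimes K_{a-1,a-1}$, the latter of opposite type.

Together with (2), these give
$$T_aK_{ab}=tP_{2a-2}K_{a-1,b}.\tag{6}$$

**Lemma 2.** The numbers $N_a=\operatorname{Tr}(P_{2a}K_{aa})$ do not depend on the type. They satisfy $N_0=1$ and
$$N_a=\frac{d_{2a-1}}{d_{2a-2}}\Bigl(1-\frac{t^2}{(q^a+q^{-a})^2}\Bigr)N_{a-1}\le qN_{a-1}.$$

*Proof.* Expand $P_{2a}$ by (1). By (K3), the first term contributes $(d_{2a-1}/d_{2a-2})N_{a-1}$. In the second term, apply (2) on both sides of $K_{aa}$. Only the middle caps survive, so this term contributes
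$$-\frac{d_{2a-2}}{d_{2a-1}}\Bigl(\frac{t\,d_{a-1}}{d_{2a-2}}\Bigr)^2N_{a-1}.$$
The formula follows from $d_{2a-1}=(q^a+q^{-a})d_{a-1}$.

Put $x=q^{-2a}$. The first factor in the formula is $q(1-x^2)/(1-q^2x^2)\le q(1+x)$. Since $t\ge2$, the second is at most $(1-x)^2/(1+x)^2$. ∎

Let $\gamma_a$ be the larger of the operator norms of $P_{2a}K_{aa}P_{2a}$ for the two types. If $2a<k$, then $P_{2a}$ is simple, so
$$\gamma_a=N_a/d_{2a}.\tag{7}$$
For a positive block matrix $\left(\begin{smallmatrix}A&B\\B^*&C\end{smallmatrix}\right)$ one has $B^*B\le\|A\|C$. Lemma 1 therefore gives
$$\|P_{2a}K_{ab}P_{2b}\|_2^2\le\gamma_aN_b.\tag{8}$$

Define
$$v_m=\|(\phi_{P_m})^\circ\|_2^2=\Bigl\|\phi_{P_m}-\frac{c_m}{d_m}P_m\Bigr\|_2^2,\qquad L_k=\Bigl(\frac{c_{k-1}}{d_{k-1}}-\frac{c_{k+1}}{d_{k+1}}\Bigr)^2\frac{d_{k-1}d_{k+1}}{d_{k+1}-d_{k-1}}.$$
We write $v_m^\pm$ to specify the left type.

**Proposition 3.** For $2\le a\le k-1$,
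$$rL_k\le\gamma_aN_{k+1-a}+\frac{t^2}{q-q^{-1}}(v_k^++v_k^-)\le\gamma_aN_{k-a}\Bigl(q+\frac{2t^2}{q-q^{-1}}\Bigr).\tag{9}$$

*Proof.* The operator $(\phi_{P_{k+1}})^\circ$ has trace zero. By (4), it acts as $\Delta=c_{k-1}/d_{k-1}-c_{k+1}/d_{k+1}$ on a projection $\Pi$ of trace $rd_{k-1}$. Cauchy–Schwarz against the traceless part of $\Pi$ gives
$$\Delta^2rd_{k-1}\le v_{k+1}(1-rd_{k-1}/d_{k+1}).$$
Hence $rL_k\le v_{k+1}$.

Now let $a,b\geq 1$ and $a+b\le k+1$. In the TL decomposition of $\bar P_aP_b$, every summand other than $P_{a+b}$ is simple. Rotating, we obtain
$$v_{a+b}=\|(P_a\otimes P_a)K_{ab}^\circ(P_b\otimes P_b)\|_2^2 .$$
Decompose both projections. The component from $P_{2j}$ to $P_{2i}$ vanishes if $i+j<k$. Thus
$$v_k=\|P_{2a}K_{ab}^\circ P_{2b}\|_2^2\qquad\text{if }a+b=k.\tag{10}$$
The two types of $K_{ab}$ give the two numbers $v_k^\pm$.

If $a+b=k+1$ and $a,b\ge2$, only the components $(a,b)$, $(a-1,b)$ and $(a,b-1)$ remain. By (3), (6) and (10),
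$$v_{k+1}=\|P_{2a}K_{ab}^\circ P_{2b}\|_2^2+t^2\kappa_av_k^{\pm}+t^2\kappa_bv_k^{\mp}.$$
With (3) and (8), this proves the first inequality. The second follows from Lemma 2 and the bound $v_k^\pm\le\gamma_aN_{k-a}$, which comes from (8) and (10). ∎

Induction on $k$ in steps of two gives $c_{k-1}d_{k+1}-c_{k+1}d_{k-1}=(\delta^2-t^2)\Sigma_k$, where $\Sigma_k=c_{k-1}d_{k-1}+c_{k-3}d_{k-3}+\cdots$. So we also have
$$L_k=\frac{(\delta^2-t^2)^2\,\Sigma_k^2}{d_{k-1}d_{k+1}(d_{k+1}-d_{k-1})}.\tag{11}$$

## 4. A triple point inequality

This section is needed only for $S_6$ and $S_7$. If $r=1$, then $P_k^\pm$ is the sum of two non-isomorphic simple objects. Let $s_\pm\ge1$ be the ratio of their dimensions.

**Lemma 4.** If $r=1$ and $D=d_{k+1}-d_{k-1}$, then
$$\sum_\pm\bigl(s_\pm+s_\pm^{-1}-2\bigr)\le\frac{D(D+2)}{d_{k-1}d_{k+1}}=\Bigl(\delta^2-4+\frac{\delta^2}{d_{k-1}d_{k+1}}\Bigr)\Bigl(1+\frac2D\Bigr).$$

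*Proof.* Choose self-adjoint $R_\pm\in\operatorname{End}(P_k^\pm)$ with trace $0$ and $\|R_\pm\|_2=1$. Computing their two eigenvalues gives
$$(\operatorname{Tr}R_\pm^3)^2=(s_\pm+s_\pm^{-1}-2)/d_k.$$
Both are orthogonal to TL, so their partial traces vanish.

On $W_{k+1}^+$ put $B_+=R_+\otimes1$, $B_-=1\otimes R_-$ and $P=P_{k+1}$. The morphisms $Z=B_+\cup_k$ and $Z'=B_-\cup_1$ are unit vectors in $\operatorname{Hom}(W_{k-1},W_{k+1})$ orthogonal to TL. Since $r=1$, they differ by a phase. Moreover $PZ=Z$ and $Z^*Z=P_{k-1}/d_{k-1}$.

Hence $\rho=ZZ^*=Z'Z'^*$ has right partial trace $R_+^2$ and left partial trace $R_-^2$, and
$$\|\rho^\circ\|_2^2=\frac1{d_{k-1}}-\frac1{d_{k+1}}=\frac D{d_{k-1}d_{k+1}}.$$

The operators $A_\pm=PB_\pm P$ have trace zero, so $\operatorname{Tr}(\rho^\circ A_\pm)=\operatorname{Tr}R_\pm^3$. By (1) and its mirror image,
$$\|A_\pm\|_2^2=\delta-2d_{k-1}/d_k=D/d_k.$$
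By (1) and (2),
$$B_+PB_-=B_+B_-+(-1)^kd_k^{-1}ZZ'^*.$$
Since $\operatorname{Tr}(B_+B_-)=0$, taking the trace gives $|\operatorname{Tr}(PB_-B_+)|=1/d_k$. Multiplying by $P$ before taking the trace then gives $|\operatorname{Tr}(A_+A_-)|\le2/d_k$.

So the Gram matrix of $A_+,A_-$ has norm at most $(D+2)/d_k$. Therefore $\sum_\pm(\operatorname{Tr}R_\pm^3)^2\le\|\rho^\circ\|_2^2(D+2)/d_k$, which is the stated inequality. The equality in the statement follows from $D^2=(\delta^2-4)d_{k-1}d_{k+1}+\delta^2$. ∎

## 5. Proof of Theorem A

Assume case (S) and $G\ne S_n$. We derive a contradiction.

### 5.1. The level is at least 7

This is known [M], with computer algebra at level 6. Here is a proof by hand.

The $S_n$-invariant tensors are spanned by partitions. All partitions of at most three points are noncrossing, so $k\ge4$. If $k=4$, the unique crossing partition of four points is $G$-invariant, so $G=S_n$.

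Every partition of five points has a singleton or two cyclically adjacent points in one block. It is therefore orthogonal to any vector killed by all caps. So $k\ne5$.

Suppose $k=6$. Write $\langle\lambda\rangle$ for the irreducible representation $(n-|\lambda|,\lambda)$ of $S_n$, and $\langle\lambda\rangle'$ for its analogue for $S_{n-1}$. On restriction, $P_2=\langle1\rangle$ and $P_4=\langle2\rangle+\langle11\rangle$. By the branching rule, $P_5^+$ is a bundle over $n$ points with fibre $\langle1\rangle'+\langle2\rangle'+\langle11\rangle'$, of dimension $f=(n-1)(n-3)$. Its total space $P_5\bar X=P_4\oplus P_6$ is the sum of
$$\begin{aligned}\operatorname{Ind}\langle1\rangle'&=\langle1\rangle+\langle2\rangle+\langle11\rangle,\\ \operatorname{Ind}\langle2\rangle'&=\langle2\rangle+\langle3\rangle+\langle21\rangle,\\ \operatorname{Ind}\langle11\rangle'&=\langle11\rangle+\langle21\rangle+\langle111\rangle.\end{aligned}$$
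Let $Q_1,Q_2,Q_{11}$ be the corresponding projections. By (5), every $G$-subrepresentation $\alpha$ of the total space satisfies
$$\operatorname{Tr}(\Pi_\alpha Q_\mu)=d(\alpha)\dim\langle\mu\rangle'/f.\tag{12}$$

For $\mu\in\{2,11\}$, the type $\langle\mu\rangle$ has multiplicity two. On its multiplicity space, $P_4$ and $Q_\mu$ have rank one, with complements $P_6$ and $Q_1$. So the trace of $P_6Q_1$ on this isotypic component equals $\operatorname{Tr}(P_4Q_\mu)=d_4\dim\langle\mu\rangle'/f$. Here $d_4=n^2-3n+1$.

Take $0\ne\alpha\subsetneq P_6$, with $S_n$-multiplicities $m_\lambda$. We have $m_{21}\le2$, and all other multiplicities are at most $1$. Equation (12) for $Q_1$ reads
$$2(n-2)d(\alpha)=2m_1(n-1)^2(n-3)+m_2d_4(n-1)(n-4)+m_{11}d_4(n-2)(n-3).$$
Modulo $n-2$ this says $2m_1\equiv2m_2$, so $m_1=m_2$. Replacing $\alpha$ by its complement if necessary, we may assume both are $0$. Then $m_{11}=1$ and $d(\alpha)=d_4(n-3)/2$. Adding up dimensions gives
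$$3d_4(n-3)=3(n-1)(n-2)+m_3n(n-1)(n-5)+2m_{21}n(n-2)(n-4)+m_{111}(n-1)(n-2)(n-3).$$
Reducing modulo $n$ shows that $n$ divides $15-6m_{111}$. So either $n=15$ and $350m_3+715m_{21}=995$, or $n=9$ and $48m_3+105m_{21}=81$. Neither is solvable. Hence $k\ge7$.

### 5.2. An explicit form of the inequality

Take $a=\lfloor(k-1)/2\rfloor\ge3$ in (9). Using (7), Lemma 2 and $d_{2a}\ge q^{2a-6}d_6$, we obtain for every admissible $t$
$$rL_k\le\begin{cases}U/q,&k\text{ odd},\\U,&k\text{ even},\end{cases}\qquad U=\frac{q^2N_3^2}{d_6}\Bigl(q+\frac{2t^2}{q-q^{-1}}\Bigr).\tag{13}$$
Here $d_6=n^3-5n^2+6n-1$ and
$$N_3=\frac{(n-t^2)\,((n-2)^2-t^2)\,(n(n-3)^2-t^2)}{\sqrt n\,(n-2)(n-3)(n^2-3n+1)}.$$

Write $t=p+p^{-1}$ with $p\ge1$, and put
$$f_k=c_{k-1}-q^{-2}c_{k+1},\qquad \ell_k=f_k^2\,q^{1-k}.$$
We have $d_{k+1}-d_{k-1}=q^{k+1}(1+q^{-2k-2})$. Since $q^2>2$, we also have $d_{k+1}/d_{k-1}\ge q^2(1+q^{-2k-2})$. Finally, the identity $c_{m+1}-pc_m=p^{-m-1}$ gives $f_{k+1}\ge pf_k$. Therefore, whenever $f_k\ge0$,
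$$L_k\ge\ell_k,\qquad f_{k+1}\ge0,\qquad \ell_{k+1}\ge(p^2/q)\,\ell_k.\tag{14}$$

Evaluation at a transposition shows that $t^2=n-2$ is admissible.

### 5.3. The case $n\ge8$

Take $t^2=n-2=q^2+q^{-2}$. Then $N_2=2(n-3)/(n-1)$. As $q^2>5$, the bracket in (13) equals $q+2\delta+4/(q^3-q)\le3\delta$. Using $N_3\le qN_2$ and $d_6\ge q^5\delta$, we get
$$U\le\frac{12(n-3)^2}{q(n-1)^2}.$$

On the other hand, $q^2f_3=(2-q^{-2})(n-3)+1\ge2(n-3)$. The identity $(q^2-p^2)(1-p^{-2}q^{-2})=2$ shows that $p^2/q^2$ increases with $n$, and this ratio exceeds $0.64$ at $n=8$. So $p^2>q$ and $(p/q)^8>1/6$. By (14),
$$L_k\ge\ell_7\ge\frac{4(n-3)^2p^8}{q^{10}}>\frac{2(n-3)^2}{3q^2}.$$
Since $(n-1)^2>18\sqrt{n-2}>18q$, this exceeds $U$, contradicting (13).

### 5.4. The case $n=7$

The following bounds are direct evaluations of the formulas in §5.2. In both rows $f_7>0$. The second row is used in §5.5.

| $n$ | $t^2$ | $q^2$ | $N_3$ | $U$ | $\ell_7$ | $\ell_8$ | $p^2/q$ |
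|---|---|---|---|---|---|---|---|
| $7$ | $5$ | $(5+\sqrt{21})/2$ | $<2.79$ | $<2.14$ | $>1.56$ | $>1.88$ | $>1.19$ |
| $6$ | $4.49$ | $2+\sqrt3$ | $<1.541$ | $<1.04$ | $>1.01$ | $>1.06$ | $>1.02$ |

For $n=7$ we have $\ell_7>U/q$, $\ell_{10}>U$ and $2\ell_8>U$. So (13) and (14) leave only $k=8$ with $r=1$.

In that case the right side of Lemma 4 is less than $3.01$, so $s_++s_-<7.01$. The operator $P_8K_{44}P_8$ is positive with trace $N_4$. The smaller summand of $P_8^\pm$ has dimension $d_8/(1+s_\pm)$, and $d_8=666$. So (10) gives
$$v_8^\pm\le\frac{(1+s_\pm)N_4^2}{d_8}-\frac{N_4^2}{d_8}\le\frac{s_\pm q^2N_3^2}{666}.$$
The first inequality of (9), with $a=3$, now yields
$$1.88<L_8\le\frac{q^3N_3^2}{139}+\frac5{\sqrt3}\cdot\frac{7.01\,q^2N_3^2}{666}<0.59+1.14,$$
a contradiction.

### 5.5. The case $n=6$

Put $t_0^2=4.49$.

**Step 1: $G$ is infinite.** Suppose that $G$ is finite. Then $h$ is the normalized trace of the regular representation. The eigenvalues of $\chi\ge0$ are algebraic integers, because $\chi$ lies in the representation ring, which has finite rank. Their power sums are integers. So the characteristic polynomial of $\chi$ lies in $\mathbb Z[x]$.

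Let $\mu_0,\mu_1$ be the proportions of eigenvalues equal to $0$ and $1$. By Siegel's theorem [S], a totally positive algebraic integer other than $1$ has trace at least $3/2$ times its degree. Hence
$$1=h(\chi)\ge\mu_1+\tfrac32(1-\mu_0-\mu_1),$$
that is, $3\mu_0+\mu_1\ge1$.

Since $k\ge7$, the characters of $P_0,P_2,P_4,P_6$ are orthonormal. Their linear combination with coefficients $1,-2,3,-3$ is $F(\chi)$, where
$$F(x)=1-2(x-1)+3(x^2-3x+1)-3(x^3-5x^2+6x-1).$$
We have $F(0)=9$ and $F(1)=-5$. Therefore $23=h(F(\chi)^2)\ge81\mu_0+25\mu_1\ge25$, which is absurd.

**Step 2: $\|\chi\|<t_0^2$ in the reduced C\*-algebra.** On $[2,\delta)$, the function $\Sigma_k/t$ increases. Indeed, $c_j/t$ is nondecreasing for $j\ge1$, because the roots of $c_j$ are symmetric about $0$ and lie in $(-2,2)$. The function $(1+d_2c_2)/t$ also increases.

So after division by $t^2(\delta^2-t^2)^2$, the left side of (13) increases with $t$, by (11), while the right side decreases. By the table and (14), inequality (13) fails at $t_0$ for every $k\ge7$. Hence no $t\in[t_0,\delta)$ is admissible.

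Each spectral value $t^2$ of $\chi$ is realized by a state with $\omega(\chi\,\cdot)=\omega(\cdot\,\chi)=t^2\omega$. So the spectrum of $\chi$, which lies in $[0,6]$, misses $[t_0^2,6)$.

If $6$ were in the spectrum, it would have a nonzero spectral projection $z$. Then $u_{ij}z=\delta_{ij}z$, so $h(\chi_\alpha z)=d(\alpha)h(z)$ for every irreducible $\alpha$. Bessel's inequality would give $\sum_\alpha d(\alpha)^2\le1/h(z)$, contradicting Step 1.

**Step 3: the principal graphs.** Fix a left type. Let $\Gamma$ be the graph whose vertices are the simple summands of the $W_m$, with edges given by adding a strand on the right. It is connected, and $d(\cdot)$ is a positive eigenfunction with eigenvalue $\delta$. Moreover
$$\|\Gamma\|^2=\lim_m\bigl(\dim\operatorname{End}W_m\bigr)^{1/m}=\|\chi\|<t_0^2.$$
Thus $\Gamma$ is infinite, by Perron–Frobenius. Its universal covering tree also has norm less than $t_0$, since closed walks at a vertex project injectively.

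For a subtree $F$ with root $o$ and adjacency operator $A_F$, put $g(F)=\langle(t_0-A_F)^{-1}o,o\rangle$. This is positive and increases with $F$. It satisfies
$$g(F)^{-1}=t_0-\sum_{F'}g(F'),\tag{15}$$
where $F'$ runs over the branches at $o$. A path with $m$ vertices, rooted at an end, has $g=c_{m-1}(t_0)/c_m(t_0)$. Writing $t_0=p+p^{-1}$, we see that every branch has $g\ge1/t_0$, and every infinite branch has $g\ge1/p$.

Consider the branches at a lift of $P_{k-1}$. By (15), their values of $g$ sum to less than $t_0$. One branch is the path $P_{k-2},\dots,P_0$, for which
$$g\ge c_5(t_0)/c_6(t_0)>0.703>0.7=p-p^{-1}.$$
There are at least two others, since $P_k$ is not simple, and one of them is infinite. After removing the path and this infinite branch, the remaining branches have total $g$ less than $1/p$.

Since $2/t_0>1/p$, exactly one branch $F$ remains, and it is finite. By (15), the branches at its root again have total $g$ less than $t_0-p=1/p$. By induction, $F$ is a path, say with $m$ vertices.

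Thus $P_k$ has exactly two simple summands. They are non-isomorphic, since a double edge would make both branches infinite. So $r=1$. The eigenfunction equation along $F$ shows that the summand at its root has dimension
$$d_{k-1}d_{m-1}/d_m<d_k/q^2.$$

This holds for both types, so $s_\pm>q^2-1=1+\sqrt3$. The left side of Lemma 4 then exceeds $3(\sqrt3-1)>2.19$. But $d_{k-1}d_{k+1}\ge71\cdot265$ and $D\ge194$, so the right side is less than $2.03$. This contradiction proves Theorem A. ∎

## 6. Proof of Theorem B

Assume case (O). By [BBCC], it suffices to prove $G\subseteq O_n^*$.

Let $[\lambda]$ denote the irreducible representation of $O_n$ with Young diagram $\lambda$. It is absent if the first two columns have more than $n$ boxes in total. On tensor powers of $V$, let $\sigma_{ij}$ be the flip of factors $i,j$, and let $e_{ij}$ be the cup-cap on those factors, so that $e_{ij}^2=ne_{ij}$. We have
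$$P_3=[3]+2[21]+[111]+[1].$$

Define $J\xi=\sum_i e_i\otimes\xi\otimes e_i$, so that $e_{13}=JJ^*$. The summand $[1]$ is the range of
$$P_3J=J-\tfrac1{n+1}(\cup_1+\cup_2).$$
On this summand, $\sigma_{13}=1$, and both $\sigma_{12}$ and $\sigma_{23}$ compress to $-1/(n+1)$. The flip $\sigma_{13}$ exchanges $\cup_1$ and $\cup_2$. These facts give
$$\frac{\operatorname{Tr}(P_2\sigma_{12})}{d_2}=\frac1{n+1},\qquad\operatorname{Tr}(P_3\sigma_{13})=n^2,\qquad\operatorname{Tr}(P_3e_{13})=n^2-\frac{2n}{n+1}.\tag{16}$$

### 6.1. The level is at most 3

Suppose $k\ge4$. Let $\alpha$ be a simple $G$-summand of $P_4$ of least dimension among those containing $[11]$, and put $M=d(\alpha)$.

**Upper bound for $M$.** Take $g=\exp(x\Xi)$ with $0\ne\Xi\in\mathfrak{so}_n$, and let $x\to0$, so that $t\to n$. By the proof of Lemma 1, $P_4K_{22}P_4$ is the conditional expectation of $yy^*$, where
$$y=P_4\sum g_{i_1j_1}g_{i_2j_2}\,e_{j_1}\otimes e_{j_2}\otimes e_{i_2}\otimes e_{i_1}=xy_0+O(x^2).$$
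The vector $y_0$ depends linearly and $O_n$-equivariantly on $\Xi$, so it lies in the $[11]$-isotypic component. It is nonzero, because $\|y\|^2=N_2$ has order $x^2$.

The conditional expectation of $y_0y_0^*$ has trace $\|y_0\|^2$ and is supported on simple summands of dimension at least $M$. Hence $\gamma_2\le(1/M+o(1))N_2$.

By Lemma 2, $N_2/(n^2-t^2)$ tends to $\nu=(n^2-4)/(n^2-2)$. Use (9) with $a=2$, divide by $(n^2-t^2)^2$, and pass to the limit using (11). This gives
$$\frac{d_{k-1}^3}{d_{k+1}(d_{k+1}-d_{k-1})}\le\frac{q^{k-4}\nu^2}M\Bigl(q+\frac{2n^2}{\sqrt{n^2-4}}\Bigr)\le\frac{3n\nu\,q^{k-4}}M.$$
Since $d_{k+1}\le(n^2-2)d_{k-1}$ and $d_{k-1}\ge q^{k-4}n(n^2-2)$, the left side is at least $q^{k-4}n/(n^2-3)$. Therefore
$$M\le\frac{3(n^2-3)(n^2-4)}{n^2-2}.\tag{17}$$

**The summand $\alpha$ contains $[4]$, $[31]$ or $[22]$.** Put $\Omega_{ij}=\sigma_{ij}-e_{ij}$, $\Omega=\sum_{i<j\le4}\Omega_{ij}$ and $H=\Omega-\Omega_{14}$. Each term of $H$ acts within three consecutive factors. So (5) and (16) give
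$$\operatorname{Tr}(\Pi_\alpha H)\ge\frac{3M}{n+1}.\tag{18}$$

By the standard Casimir formula, $\Omega$ acts on $[\lambda]\subset V^{\otimes4}$ as
$$\operatorname{ct}(\lambda)-\tfrac12(4-|\lambda|)(n-1),$$
where $\operatorname{ct}(\lambda)$ is the sum of the contents of the boxes. Also $H\le\Omega+1+(n-2)e_{14}/n$, and the projection $e_{14}/n$ has range $[2]+[11]+[\varnothing]$.

On the types $[211],[1111],[2],[11],[\varnothing]$, the operator $\Omega+1$ takes the nonpositive values $-1,\,-5,\,3-n,\,1-n,\,3-2n$. So in $\operatorname{Tr}(\Pi_\alpha H)$:

- the type $[11]$ contributes at most $-\dim[11]$;
- the type $[2]$, if present, contributes at most $\dim[2]$;
- the other three types contribute at most $0$.

Suppose that $\alpha$ contained only these five types. Then (18) would force $[2]$ to be present, so $M\ge n^2-1$. This gives $3(n-1)\le\dim[2]-\dim[11]=n-1$, which is false.

**Lower bound for $M$.** Take one copy of $[\lambda]\subset\alpha$ with $\lambda\in\{4,31,22\}$. The right partial trace of its projection has trace $\dim[\lambda]$. By (5), it has norm at most $M/d_3$. Its support is a quotient of $[\lambda]\otimes V$ inside $V^{\otimes3}$, so it consists of at most one copy of each $[\mu]$ obtained by removing a box from $\lambda$. Hence
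$$\frac M{d_3}\ge\frac{\dim[\lambda]}{\sum_\mu\dim[\mu]}.$$
For $\lambda=4,\,31,\,22$, the right side is respectively
$$\frac{(n+1)(n+6)}{4(n+4)},\qquad\frac{(n^2-1)(n-2)(n+4)}{4n(n^2+n-4)},\qquad\frac{(n+1)(n-3)}{4(n-2)}.$$
The last case occurs only for $n\ge4$.

For $n\ge4$, all three numbers are at least $5/8$, whereas (17) gives $M/d_3<3/5$. For $n=3$ we get $M\ge21\cdot\frac7{12}$, so $M\ge13$, whereas (17) gives $M\le90/7<13$. Thus $k\le3$.

### 6.2. Levels 2 and 3

If $k=2$, then $\sigma_{12}$ is an intertwiner, so $G=O_n$.

Let $k=3$. Let $\beta\subset P_3$ be any nonzero $G$-subrepresentation not containing $[3]$. Such a $\beta$ exists because $P_3$ is reducible. By (5) and (16),
$$\operatorname{Tr}(\Pi_\beta\sigma_{12})=\operatorname{Tr}(\Pi_\beta\sigma_{23})=\frac{d(\beta)}{n+1}>0.\tag{19}$$
If $\beta$ contained zero or two copies of $[21]$, these traces would be nonpositive. So every such $\beta$ contains exactly one copy. It follows that $P_3$ has exactly two simple summands, one of which contains $[3]$. Hence $r=1$.

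Let $m,m'\in\{0,1\}$ be the multiplicities of $[1]$ and $[111]$ in $\beta$. On the $[21]$-isotypic component we have $\sigma_{12}+\sigma_{23}=-\sigma_{13}$. Let $\theta$ be the normalized trace of this operator on the copy lying in $\beta$. Since $\dim[21]=n(n^2-4)/3$, equation (19) gives
$$(n+1)\theta=2+(n-1)m'+\frac{12m}{n^2-4}.\tag{20}$$
In particular $\theta\dim[21]>mn$, so $\operatorname{Tr}(\Pi_\beta\sigma_{13})<0$. By (16), the operator $R=\Pi_\beta^\circ=\Pi_\beta-\frac{d(\beta)}{d_3}P_3$ is therefore not orthogonal to $\sigma_{13}$.

Since $r=1$, $R$ is an eigenvector of the one-step rotation of the six legs. This rotation fixes $\sigma_{13}$, so it fixes $R$. The diagrams $\sigma_{12}\sigma_{23}$ and $\sigma_{23}\sigma_{12}$ are rotations of each other. Hence $\operatorname{Tr}(R[\sigma_{12},\sigma_{23}])=0$.

The commutator is a real antisymmetric matrix, so it has zero trace against the real projections onto $P_3$, $[1]$ and $[111]$. It therefore has zero trace on the copy of $[21]$ in $\beta$. By (19), so does $\sigma_{12}-\sigma_{23}$.

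On the two-dimensional multiplicity space of $[21]$, the operators
$$\sigma_{12}+\sigma_{23},\qquad(\sigma_{12}-\sigma_{23})/\sqrt3,\qquad i[\sigma_{12},\sigma_{23}]/\sqrt3$$
form a triple of Pauli matrices. Their expectations in a unit vector have squares summing to $1$. Since $\theta>0$, we get $\theta=1$.

Now (20) reads $(n-1)(n^2-4)(1-m')=12m$. For $n\ge3$ this forces $m'=1$ and $m=0$. So $\beta$ is exactly the $(-1)$-eigenspace of $\sigma_{13}$ in $P_3$, and $\sigma_{13}P_3=P_3-2\Pi_\beta$ is a $G$-intertwiner.

The operator $\sigma_{13}(1-P_3)$ lies in TL, because $\sigma_{13}$ exchanges the two cups. Hence $\sigma_{13}$ is a $G$-intertwiner. This says that $abc=cba$ for all entries $a,b,c$ of $u$. Thus $G\subseteq O_n^*$, and Theorem B follows. ∎
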